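\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\T{\mathbb{T}}
\def\D{\mathcal{D}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\Q{\mathcal{Q}}
\def\P{\mathcal{P}}
\def\J{\mathcal{J}}
\def\px{\partial_x}

\begin{document}
\title[Sharp unconditional well-posedness]{The sharp threshold for unconditional well-posedness of dispersive equations between Benjamin--Ono and KdV}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the spaces $H^s$, $s\ge0$, in which $u_t+\px D_x^\alpha u+\px(u^2)=0$, $1\le\alpha\le2$, is unconditionally well-posed, on the line and on the circle. If $\alpha\ge5/4$, this holds for every $s\ge0$. If $\alpha<5/4$, it holds if and only if $s>\frac14(\sqrt6-\sqrt{4\alpha+1})^2$. In particular, weak solutions of the Benjamin--Ono equation are not unique in $C_tL^2_x$. Except at the point $(\alpha,s)=(5/4,0)$, the results cover a class of dispersions containing that of the Intermediate Long Wave equation. We also prove global well-posedness in $L^2(\T)$ for all $1<\alpha\le2$.
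\end{abstract}
\maketitle

\section{Introduction}
The family
\begin{equation}\label{fkdv}
u_t+\px D_x^\alpha u+\px(u^2)=0,\qquad 1\le\alpha\le2,
\end{equation}
joins the Benjamin--Ono equation ($\alpha=1$) to the KdV equation ($\alpha=2$). Its Cauchy theory at low regularity is well developed. Following Tao's gauge transform \cite{T2}, well-posedness in $L^2$ was obtained for $\alpha=1$ in \cite{IK,Mo}, and for $1<\alpha<2$ on the line in \cite{HIKK}. Negative indices were reached in \cite{GKT,KLV} for $\alpha=1$ and in \cite{AL} for $\alpha>1$ on the line. On the circle, Schippa \cite{Sc} treated $L^2$ for $\alpha>3/2$, and $H^s$ with $s>3/2-\alpha$ for $1<\alpha\le3/2$. These theorems give uniqueness in an auxiliary space, or among limits of smooth solutions.

Since \eqref{fkdv} makes sense for every $u\in L^\infty_tL^2_x$, one may ask, after Kato \cite{Ka}, whether uniqueness holds in the whole of $L^\infty_tH^s_x$. Well-posedness is then called unconditional. For KdV this is true in $L^2$ \cite{Zh,BIT}. Molinet and Vento \cite{MV} proved it on $\R$ and $\T$ for $s\ge1-\alpha/2$, $(\alpha,s)\ne(1,1/2)$. For the Benjamin--Ono equation it was extended to $s>1/6$ on $\T$ by Kishimoto \cite{Ki}, and to $s>3-\sqrt{33/4}\approx0.128$ on $\R$ and $\T$ by Mosincat and Pilod \cite{MP}. Recently Molinet and Zhu \cite{MZ} reached $L^2(\R)$ for $\alpha>55/38$, and announced $s>1/10$ for $\alpha=1$. In the other direction, Christ \cite{Ch} and Gismondi, Ma, Pathak and Radu \cite{GMPR} constructed nonunique generalized solutions of KdV, whose square is not integrable. We know of no earlier example of nonuniqueness for \eqref{fkdv} in $L^\infty_tL^2_x$.

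In this paper we find the exact threshold. It comes from the following heuristic. Suppose that for each $N$ the part $u_N$ of the solution at frequency $N$ has size $N^{-s}$ and evolves freely during a time $N^{-\alpha-y}$. The density $u_M^2$ then travels a distance $M^{-y}$, so it can force the frequency $N$ without cancellation only if $M\ge N^{1/y}$. This forcing has mass $N^{-2s/y}$. By the Strichartz estimate it changes $u_N$ by $N^{5/4-\alpha-3y/4-2s/y}$ during the time $N^{-\alpha-y}$. The scenario can thus sustain itself only if
\begin{equation}\label{heur}
\frac54-\alpha+s\ \ge\ \frac{2s}y+\frac{3y}4 ,
\end{equation}
and the minimum over $y$ of the right-hand side is $\sqrt{6s}$. When \eqref{heur} has no solution, we lower $y$ step by step and deduce that every weak solution obeys an $L^4$ Strichartz estimate, which implies uniqueness. When it has a solution, we realize the scenario by convex integration.

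\subsection{Presentation of the results}
Let $\K=\R$ or $\T=\R/2\pi\Z$. We consider real solutions of
\begin{equation}\label{eq}
u_t+Lu+\px(u^2)=0,\qquad L=ip(D),\quad D=-i\px .
\end{equation}
\begin{hypothesis}\label{hyp}
The symbol $p\in C^1(\R)\cap C^\infty(\R\setminus\{0\})$ is real and odd, and $p'''\in L^1(0,1)$. For some $\alpha\in[1,2]$ and all large $\xi$ we have $|p''(\xi)|\sim\xi^{\alpha-1}$ and $|p^{(j)}(\xi)|\lesssim_j\xi^{\alpha+1-j}$, $j\ge3$.
\end{hypothesis}
\begin{remark}
This requires more smoothness than the hypothesis of \cite{MV}, but contains its examples: $\xi|\xi|^\alpha$, the Intermediate Long Wave symbol $\xi^2\coth\xi$, and the Smith symbol $\xi\sqrt{1+\xi^2}$.
\end{remark}
For $1\le\alpha\le5/4$ we set
$$
s_*(\alpha)=\tfrac14\big(\sqrt6-\sqrt{4\alpha+1}\big)^2 ,
$$
which is the smaller root of $\sqrt{6s}-s=\frac54-\alpha$.
\begin{theorem}\label{main}
Let $\K=\R$ or $\T$ and assume Hypothesis \ref{hyp}.
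\begin{enumerate}
\item Suppose that $\alpha\le5/4$ and $s>s_*(\alpha)$, or that $\alpha>5/4$ and $s\ge0$, or that $p(\xi)=\xi|\xi|^{5/4}$ and $s=0$. Then \eqref{eq} is unconditionally locally well-posed in $H^s(\K)$, and globally if $\alpha>1$.
\item If $\alpha<5/4$, then \eqref{eq} has a solution $u\in C([0,1];H^{s_*(\alpha)}(\K))$ with $u(0)=0$ and $u\not\equiv0$.
\end{enumerate}
\end{theorem}
\begin{corollary}
Equation \eqref{fkdv} is unconditionally well-posed in $L^2(\K)$ if and only if $\alpha\ge5/4$. For $s\ge0$, the Benjamin--Ono and Intermediate Long Wave equations are unconditionally locally well-posed in $H^s(\K)$ if and only if $s>\frac14(11-2\sqrt{30})\approx0.0114$.
\end{corollary}
\begin{remark}
For \eqref{fkdv} no case is left open. For general symbols we do not settle the single point $(\alpha,s)=(5/4,0)$. There we use a restriction theorem of Wu \cite{Wu}, which is stated for a fixed curve.
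\end{remark}
Existence follows from our second result, which on the circle extends \cite{Sc}. The spaces $X^s_T\subset L^\infty_TH^s\cap L^4_{T,x}$ are defined in Section \ref{s2}.
\begin{theorem}\label{cond}
Assume Hypothesis \ref{hyp} and let $s\ge0$, $(\alpha,s)\ne(1,0)$. Set $r=0$ if $\alpha>1$, and fix $0<r\le\min(s,1)$ if $\alpha=1$. For $u_0\in H^s(\K)$ there are $T=T(s,r,\|u_0\|_{H^r})>0$ and a solution $u\in C([0,T];H^s)\cap X^s_T$ with $u(0)=u_0$. It is unique in $X^r_T$, depends continuously on $u_0$, and has constant $L^2$ norm. In particular it is global if $\alpha>1$.
\end{theorem}

We borrow several ideas. Strichartz estimates on frequency dependent time intervals come from \cite{KT}. Our starting estimate \eqref{start} is, in substance, that of \cite{MZ}, and we use the resonance relation as in \cite{MV}. The combination of a normal form with a gauge transform follows \cite{HIKK,IT,AL}; see also \cite{Sa}. We freeze the low frequencies of the data as in \cite{IK}, and build the gauge one dyadic block at a time as in \cite{T1}. Convex integration for fluids is due to De Lellis and Sz\'ekelyhidi \cite{DS}, and its intermittent form with temporal correctors to Buckmaster and Vicol \cite{BV}. Cancelling a stress on time average with one moving bump is an idea of Bru\`e, Colombo and Kumar \cite{BCK}.

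Section \ref{s2} collects notation and linear estimates. Theorem \ref{cond} is proved in Section \ref{s3}, and the two parts of Theorem \ref{main} in Sections \ref{s4} and \ref{s5}. The appendix treats the point $(5/4,0)$.

\section{Notation, function spaces and preliminary lemmas}\label{s2}
\subsection{Notation}
Let $\eta\in C_0^\infty(-2,2)$ be even, with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. Frequencies $K,M,N\ge1$ are dyadic, except in Section \ref{s5}. We set $P_1=\eta(D)$, $P_N=\eta(D/N)-\eta(2D/N)$ for $N\ge2$, and $u_N=P_Nu$. We write $K\ll N$ if $K\le N/C_0$, where $C_0$ is a large constant depending on $p$. For large $N$,
\begin{equation}\label{dec}
P_N(u^2)=2\sum_{K\ll N\sim M}P_N(u_Ku_M)+\sum_{K\sim M\gtrsim N}P_N(u_Ku_M).
\end{equation}
We call these pairs $(K,M)$ low-high and high-high respectively, and denote the set of all of them by $\Gamma_N$.

A multilinear Fourier multiplier has \emph{size} $\mu$ if it is a superposition of products of translates of its arguments against a measure of mass $O(\mu)$. It then obeys H\"older's inequality with constant $O(\mu)$. This is the case if, in some linear coordinates, its symbol is $\mu$ times a smooth bump adapted to a box.

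Let $\tilde p=(1-\eta(2\xi))p$, a smooth symbol equal to $p$ for $|\xi|\ge1$. We put
$$
\D=\partial_t+i\tilde p(D),\qquad\Omega(\xi_1,\xi_2)=\tilde p(\xi_1+\xi_2)-\tilde p(\xi_1)-\tilde p(\xi_2),
$$
and we write $L=\px\Lambda$, where $\Lambda$ has symbol $p(\xi)/\xi$.

A solution is a real $u\in L^\infty(0,T;L^2)$ satisfying \eqref{eq} in distributions. We take $T\le1$. Each $u_N$ is Lipschitz in time, so $u(0)$ is well defined. On $\T$ the mean $m$ is conserved. In Sections \ref{s3} and \ref{s4} we take it to be zero, replacing $u$ by $u(t,x+2mt)-m$.

\subsection{Function spaces}
We write $L^q_I=L^q(I\times\K)$ and $L^q_T=L^q_{[0,T]}$, and we set
$$
c_N(u)=\|u_N\|_{L^\infty_TL^2}+\|u_N\|_{L^4_T},\qquad\|u\|_{X^\omega_T}^2=\sum_N\omega_N^2c_N(u)^2 .
$$
The weight $\omega_N=N^s$ gives $X^s_T$, and $H^\omega$ denotes the corresponding weighted $L^2$ space.

The \emph{profile} of $u_N$ is $f_N(t)=e^{tL}u_N(t)$. We extend $u$ to $t\in\R$ by taking the profiles constant on both sides of $[0,T]$. The operator $Q_{\le\lambda}$ applies the multiplier $\eta(D_t/\lambda)$ to the profile, and $Q_{>\lambda}=1-Q_{\le\lambda}$. Both are bounded on $L^\infty_tL^2_x$.

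Let $\|u_N\|_{\A(I)}$ be the infimum of $\sum_n\|\varphi_n\|_{L^2}$ over the representations $u_N=\sum_ne^{i\theta_nt}e^{-tL}\varphi_n$ on $I$, with $\theta_n\in\R$. Lebesgue estimates for free waves and their products transfer to $\A(I)$. If $\varpi$ is the modulus of continuity of $f_N$, Bernstein's theorem on absolutely convergent Fourier series gives
\begin{equation}\label{bern}
\|u_N\|_{\A(I)}\lesssim\|u_N\|_{L^\infty_IL^2}+\sum_{j\ge0}2^{j/2}\varpi(2^{-j}|I|).
\end{equation}

\subsection{Preliminary lemmas}
Let $|\xi|_{\min}$ and $|\xi|_{\max}$ be the least and the greatest of $|\xi_1|$, $|\xi_2|$, $|\xi_1+\xi_2|$.
\begin{lemma}\label{res}
If $|\xi|_{\max}$ is large, then $|\Omega|\sim|\xi|_{\min}|\xi|_{\max}^\alpha$. If $|\xi_1|\lesssim|\xi_2|\sim|\xi_1+\xi_2|$ and $|\xi_2|$ is large, then
$$
|\partial_{\xi_1}^j\partial_{\xi_2}^k(\xi_1/\Omega)|\lesssim\langle\xi_1\rangle^{-j}|\xi_2|^{-\alpha-k}.
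$$
\end{lemma}
\begin{proof}
Use $\Omega=\xi_1\int_0^1(\tilde p'(\xi_2+\theta\xi_1)-\tilde p'(\theta\xi_1))\,d\theta$. For the first claim we may assume by symmetry that $0<\xi_1\le\xi_2$. The integrand then has a fixed sign and size $\xi_2^\alpha$. The second claim follows by differentiating $\Omega/\xi_1$.
\end{proof}

\begin{lemma}\label{str}
Let $|I|\lesssim N^{-\alpha}$. Let $\phi,\psi$ be free waves of unit $L^2$ norm, with frequencies $|\xi|\sim N$ and $|\xi|\le2K$ respectively, where $K\ll N$. Then
$$
\|\phi\|_{L^4_IL^\infty}\lesssim N^{\frac{1-\alpha}4},\qquad\|\phi\psi\|_{L^2_I}\lesssim N^{-\frac\alpha2}.
$$
\end{lemma}
\begin{proof}
We may take $N$ large. On $\R$, the kernel of $e^{-tL}$ smoothly truncated to $|\xi|\sim N$ is $O((N^{\alpha-1}|t|)^{-1/2})$ by van der Corput's lemma. Away from the region $|x|\sim N^\alpha|t|$ it is $O(N(N|x|+N^{\alpha+1}|t|)^{-2})$. For $|t|\lesssim N^{-\alpha}$ the first bound therefore survives periodization, and the $TT^*$ argument gives the first estimate. The second follows from Plancherel's theorem, because $\xi\mapsto p(\xi)+p(k-\xi)$ has derivative of size $N^\alpha$ on the relevant intervals. On $\T$ this means that $O(1)$ integers are mapped into any interval of length $N^\alpha$.
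\end{proof}

Fix an even cutoff $\chi_N=\chi(\cdot/N)$, equal to $1$ for $N/4\le|\xi|\le4N$ and supported in $N/8\le|\xi|\le8N$. A function with spectrum in the latter set is called \emph{localized}. We define
$$
A[a]=\chi_N(D)(a\px+\px a)\chi_N(D),\qquad\P_0=\D+A[a_0],
$$
where $a_0=P_1u(0)$ on $\R$ and $a_0=0$ on $\T$.
\begin{lemma}\label{lin}
Let $N$ be large, $h$ localized, $t_0\in I$ and $|I|\le1$. With constants depending on $\|a_0\|_{L^2}$,
\begin{align}
\|h\|_{L^\infty_IL^2}+|I|^{-\frac18}\|h\|_{L^4_I}&\lesssim\|h(t_0)\|_{L^2}+|I|^{\frac18}\|\P_0h\|_{L^{4/3}_I},\label{L1}\\
\|h\|_{L^4_T}&\lesssim\|h\|_{L^\infty_TL^2}+\|h\|_{L^\infty_TL^2}^{6/7}\|\P_0h\|_{L^{4/3}_T}^{1/7}.\label{L2}
\end{align}
\end{lemma}
\begin{proof}
The flow of $\P_0$ is unitary and preserves every annulus containing the support of $\chi_N$. By duality and the Christ--Kiselev lemma \cite{CK}, it suffices to prove \eqref{L1} when $\P_0h=0$ and $h$ has frequencies $|\xi|\sim N$.

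On $\T$ we may assume that the frequencies are positive. The function $p(\xi)+p(k-\xi)$ has second derivative $\gtrsim1$ in modulus, so it maps $O(|I|^{-1/2})$ integers into any interval of length $|I|^{-1}$. Plancherel's theorem gives $\|h^2\|_{L^2_I}^2\lesssim|I|^{1/2}\|h(t_0)\|_{L^2}^4$.

On $\R$ let $\Psi'=a_0$, $m(\xi)=2\xi\chi_N^2/p'$ and $\psi=x\xi-\Psi(x)m(\xi)$. Define
$$
Vf(x)=(2\pi)^{-1/2}\int e^{i\psi}\tilde\chi(\xi)f(\xi)\,d\xi ,
$$
where $\tilde\chi$ is a cutoff to $|\xi|\sim N$ equal to $1$ on the spectrum of $h$. The kernel of $Ve^{-itp}V^*$ has phase $(x-x')(\xi-\bar am(\xi))-tp(\xi)$, where $\bar a=(\Psi(x)-\Psi(x'))/(x-x')$ is bounded and $m^{(j)}=O(N^{1-\alpha-j})$. We draw three conclusions.

(a) $V$ is bounded on $L^2$, and remains so if we insert an amplitude whose $j$-th $\xi$-derivative is $O(N^{-j})$ for $j\le2$. This follows from two integrations by parts and Schur's test.

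(b) The kernel of $VV^*-\tilde\chi^2(D)$ is $O(N^{1-\alpha}\langle N(x-x')\rangle^{-2})$, as one sees by differentiating in $\bar a$. Hence $\|h-VV^*h\|_{L^4_x}\lesssim\|h\|_{L^2_x}$.

(c) The kernel of $Ve^{-itp}V^*$ is $O(|t|^{-1/2})$. Use van der Corput's lemma if $|x-x'|\lesssim N^\alpha|t|$, and integration by parts otherwise. Hence $\|Ve^{-itp}f\|_{L^8_tL^4_x}\lesssim\|f\|_{L^2}$.

Let $p_N$ be $p$ times a cutoff to $|\xi|\sim N$ equal to $1$ near the supports of $\tilde\chi$ and $\chi_N$. For $q=p_N$ and $q=\xi\chi_N^2$, Taylor's formula in $y$ gives
$$
e^{-i\psi}q(D)e^{i\psi}=\int\check q(y)e^{-iy\xi}e^{i(\Psi(x)-\Psi(x-y))m(\xi)}dy=q-a_0mq'+\varrho .
$$
Here $|\varrho|\lesssim N^{1-\alpha}\int|\check q|y^2dy\lesssim1$, and each $\xi$-derivative of $\varrho$ gains $N^{-1}$. Moreover $A[a_0]-2a_0\px\chi_N^2(D)$ is bounded on $L^2$. By the choice of $m$ and by (a), $(ip_N(D)+A[a_0])V-V\,ip$ is bounded on $L^2$. Taking adjoints, we get $\|(\partial_t+ip)V^*h\|_{L^2}\lesssim\|h\|_{L^2}$. Now (b), (c) and H\"older's inequality give \eqref{L1}.

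For \eqref{L2}, cut $[0,T]$ into at most $2n$ intervals of length at most $1/n$, each carrying at most a fraction $1/n$ of $\|\P_0h\|_{L^{4/3}_T}^{4/3}$. Then \eqref{L1} gives $\|h\|_{L^4_T}\lesssim n^{1/8}\|h\|_{L^\infty_TL^2}+n^{-3/4}\|\P_0h\|_{L^{4/3}_T}$, and we optimize in $n\ge1$.
\end{proof}

\section{Well-posedness in $X^s_T$}\label{s3}
\subsection{Renormalization}\label{ren}
Let $u$ be a solution and $N$ large. Constants may depend on $\|u\|_{L^\infty_TL^2}$. By \eqref{dec},
$$
\D u_N+A[u_{\ll N}]u_N+\sum_{\Gamma_N}\Q_{K,M}(u_K,u_M)=0,\qquad u_{\ll N}=\sum_{K\ll N}u_K .
$$
Let $\varphi_N$ be the symbol of $P_N$. For high-high pairs, $\Q_{K,M}$ has symbol $i(\xi_1+\xi_2)\varphi_N(\xi_1+\xi_2)$. For low-high pairs it has symbol
$$
2i(\xi_1+\xi_2)\varphi_N(\xi_1+\xi_2)-i(\xi_1+2\xi_2)\varphi_N(\xi_2),
$$
which vanishes at $\xi_1=0$. Thus $\Q_{K,M}$ has size $\min(K,N)$ and localized output. Dividing its symbol by $i\Omega$ gives, by Lemma \ref{res}, an operator $\B_{K,M}$ of size $M^{-\alpha}$ such that
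$$
\D\B(f,g)=\B(\D f,g)+\B(f,\D g)+\Q(f,g).
$$

Let $v_1=u_1$. For $K\ge2$ let $v_K$ be either $u_K$ (in this section) or $Q_{\le\lambda_K}u_K$ for some $\lambda_K$ (in Section \ref{s4}). Set
$$
a=\sum_{K\ll N}v_K,\qquad g=u_N+\sum_{\Gamma_N}\B(v_K,v_M).
$$
Then $(\D+A[a])g=\C$, where
\begin{equation}\label{C}
\begin{split}
\C={}&\sum_{\Gamma_N}\big\{\B(\D v_K,v_M)+\B(v_K,\D v_M)+A[a]\B(v_K,v_M)\big\}\\
&+A[a-u_{\ll N}]u_N+\sum_{\Gamma_N}\big\{\Q(v_K,v_M)-\Q(u_K,u_M)\big\}.
\end{split}
\end{equation}
Bernstein's inequality at the output frequency gives
\begin{equation}\label{g}
\|g-u_N\|_{L^\infty_TL^2\cap L^4_T}\lesssim N^{3/4}\sum_{\Gamma_N}M^{-\alpha}\|u_K\|_{L^\infty_TL^2}\|u_M\|_{L^\infty_TL^2}.
\end{equation}

Write $a=a_0+\sum_{K\ll N}\px\Phi_K$. Here $\Phi_K=\px^{-1}v_K$, except that on $\R$ we take $\Phi_1=-\int_0^tP_1(u^2+\Lambda u)\,dt'$. Note that $\Phi_1$ and $\D\Phi_1$ are bounded in $L^\infty_TL^2$, with Lipschitz dependence on $u\in L^\infty_TL^2$.

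\begin{lemma}\label{gauge}
There are operators $U(t)$ and $E(t)$, preserving localized functions, such that
\begin{equation}\label{key}
\P_0(Ug)=U\C+Eg .
\end{equation}
The operators $U^{\pm1}(t)$ are uniformly bounded on every $L^q(\K)$, and $e(t)=\|E(t)\|_{L^4\to L^{4/3}}$ satisfies
\begin{equation}\label{e}
\|e\|_{L^2(0,T)}\lesssim N^{1-\alpha}\Big\{\sum_{K\ll N}\|\D\Phi_K\|_{L^2_T}+\Big(\|a_0\|_{L^4_T}+\sum_{K\ll N}K\|\Phi_K\|_{L^4_T}\Big)^2\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathsf a(\xi_1,\xi_2)$ be the symbol of $(a,f)\mapsto A[a]f$, and let $(\Phi,f)\mapsto B[\Phi]f$ have symbol $\mathsf b=\mathsf a\,\xi_1/\Omega$. On functions $\Phi$ at frequency $K\ll N$ it has size $N^{1-\alpha}$. For $B_K=B[\Phi_K]$ we have
$$
[\D,B_K]=B[\D\Phi_K]+A[\px\Phi_K],\qquad\|B_K\|_{L^q\to L^q}\lesssim\|\Phi_K\|_{L^\infty}\lesssim K^{-1/2}.
$$
For $0\le\theta\le1$ let $a^\theta=a_0+\sum_{K'<K}\px\Phi_{K'}+(1-\theta)\px\Phi_K$ and $\P^\theta=\D+A[a^\theta]$. Differentiating $e^{(1-\theta)B_K}\P^\theta e^{\theta B_K}$ in $\theta$, we find
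$$
\P^1e^{B_K}=e^{B_K}\P^0+\int_0^1e^{(1-\theta)B_K}\big(B[\D\Phi_K]+[A[a^\theta],B_K]\big)e^{\theta B_K}d\theta .
$$
The commutator is trilinear in $(\Phi_K,a^\theta,f)$, with symbol
$$
\mathsf a(\xi_1',\xi_2+\xi_1)\,\mathsf b(\xi_1,\xi_2)-\mathsf b(\xi_1,\xi_2+\xi_1')\,\mathsf a(\xi_1',\xi_2),\qquad|\xi_1|,|\xi_1'|\le2K .
$$
Both $\mathsf a$ and $\mathsf b$ are smooth at scale $N$ in their second variable. By the mean value theorem the commutator therefore has size $KN^{1-\alpha}$. We take $U=e^{B_1}e^{B_2}e^{B_4}\cdots$, the product being over $K\ll N$, and apply the identity to each factor, starting with the highest $K$. All partial products are bounded because $\sum K^{-1/2}<\infty$. H\"older's inequality gives \eqref{e}.
\end{proof}

\subsection{A priori estimates}
Let $r$ be as in Theorem \ref{cond} and put $\epsilon=(\alpha-1)/2$, so that $r+\epsilon>0$. Let $\tau_N(u)^2=\sum_{M\gtrsim N}c_M(u)^2$. We call $\omega$ admissible if $\omega_1=1$ and $2^r\le\omega_{2N}/\omega_N\le2^{s+2}$. For such weights,
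\begin{equation}\label{tau}
\sum_N\omega_N^2N^{-2\epsilon}\tau_N(u)^2\lesssim\|u\|^2_{X^\omega_T}.
\end{equation}
\begin{proposition}\label{apr}
Let $u,u'$ be solutions with $X^r_T$ norms at most $R$. Let $N$ be large and set $\delta_N=(T^{1/8}+N^{-1/4})N^{-\epsilon}$. Then
\begin{equation}\label{ap1}
c_N(u)\le C\|u_N(0)\|_{L^2}+C_R\,\delta_N\tau_N(u),
\end{equation}
where $C$ depends only on $\|u\|_{L^\infty_TL^2}$. If $u(0)=u'(0)$ and $w=u-u'$, then
\begin{equation}\label{ap2}
c_N(w)\le C_R\,\delta_N\tau_N(w)+C_R\|w\|_{X^r_T}\big(c_N(u')+\delta_N\tau_N(u)+\delta_N\tau_N(u')\big).
\end{equation}
\end{proposition}
\begin{proof}
We take $v_K=u_K$, so the second line of \eqref{C} vanishes. By the Littlewood--Paley inequality, $\|a\|_{L^4_T}\lesssim R$ and $\|P_K(u^2)\|_{L^2_T}\lesssim R\tau_K(u)$. Hence, with constants depending on $R$,
$$
c_K(u)+K^{-1}\|\D u_K\|_{L^2_T}+\|\D\Phi_K\|_{L^2_T}\lesssim\tau_K(u)\lesssim K^{-r}.
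$$
Moreover
$$
\sum_{\Gamma_N}M^{1-\alpha}K^{-r}+N^{1-\alpha}\Big(\sum_{K\ll N}K^{-r}\Big)^2\lesssim N^{-\epsilon}.
$$
H\"older's inequality now gives $\|\C\|_{L^{4/3}_T}\lesssim N^{-\epsilon}\tau_N(u)$ and $\|e\|_{L^2}\lesssim N^{-\epsilon}$. The right-hand side of \eqref{g} is $O(N^{-1/4-\epsilon}\tau_N(u))$. Applying \eqref{L1} to \eqref{key} proves \eqref{ap1}.

For \eqref{ap2}, both solutions have the same operator $\P_0$, and $Ug=U'g'$ at $t=0$. The quantities $g$ and $\C$ are sums of multilinear terms, and each exponential is a norm convergent series in $B_K$. The same estimates, with one factor replaced by a difference, therefore give
$$
\|U^{\pm1}-U'^{\pm1}\|_{L^q\to L^q}\lesssim\|w\|_{X^r_T},\qquad\big\|\|E-E'\|_{L^4\to L^{4/3}}\big\|_{L^2(0,T)}\lesssim N^{-\epsilon}\|w\|_{X^r_T}.
$$
They also bound $\|\C-\C'\|_{L^{4/3}_T}$ and $N^{1/4}\|g-g'-w_N\|_{L^\infty_TL^2\cap L^4_T}$ by
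$$
N^{-\epsilon}\big(\tau_N(w)+\|w\|_{X^r_T}(\tau_N(u)+\tau_N(u'))\big).
$$
We apply \eqref{L1} to $Ug-U'g'$ and conclude by writing
$$
g-g'=U^{-1}(Ug-U'g')+(U^{-1}-U'^{-1})U'g'.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{cond}}
We use Proposition \ref{apr} for $N>N_1$. For $N\le N_1$ and $T\le N_1^{-1}$, Duhamel's formula and Bernstein's inequality give
$$
c_N(u)\lesssim\|u_N(0)\|_{L^2}+TN_1^{3/2}\|u\|^2_{L^\infty_TL^2},\qquad c_N(w)\lesssim TN_1^{3/2}R\|w\|_{L^\infty_TL^2}.
$$
Since $\sum_{N>N_1}N^{2r}c_N(u')^2\to0$ as $N_1\to\infty$, estimates \eqref{ap2} and \eqref{tau} give $\|w\|_{X^r_T}\le\frac12\|w\|_{X^r_T}$ when $N_1$ is large and then $T$ is small. Iterating in time proves uniqueness.

For $H^\infty$ data, the classical energy method (see \cite{ABFS}) gives a smooth solution with constant $L^2$ norm, which persists as long as its $H^2$ norm is bounded. By \eqref{ap1}, \eqref{tau} and a continuity argument, its $X^r_T$ norm is controlled for some $T=T(s,r,\|u_0\|_{H^r})$. The same estimates then give
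\begin{equation}\label{om}
\|u\|_{X^\omega_T}\lesssim\|u_0\|_{H^\omega}
\end{equation}
for every admissible $\omega$. Taking $\omega_N=N^2$ shows that the solution exists on $[0,T]$.

Let smooth data $u_0^n$ converge to $u_0$ in $H^s$. They are bounded in $H^\omega$ for some admissible $\omega$ with $N^{-s}\omega_N\uparrow\infty$. By \eqref{om} and Ascoli's theorem, a subsequence of the solutions converges in $C([0,T];L^2_{loc})$ to a solution $u\in X^\omega_T$. Thus $u\in C([0,T];H^s)$, it satisfies \eqref{om}, and $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$. By uniqueness, the $L^2$ norm of every $X^r_T$ solution is nonincreasing. By the symmetry $(t,x)\mapsto(-t,-x)$ it is constant.

Finally, let arbitrary data converge in $H^s$. The same compactness argument and uniqueness show that the solutions converge in $C([0,T];L^2_{loc})$. Conservation of the $L^2$ norm upgrades this to $C([0,T];L^2)$, and \eqref{om} to $C([0,T];H^s)$. \qed

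\section{Unconditional well-posedness}\label{s4}
Let $u\in L^\infty_TH^s$ be a solution, with $(\alpha,s)$ as in Theorem \ref{main}(1). By Theorem \ref{cond} it suffices to show that $u\in X^r_T$, for $r=0$ if $\alpha>1$ and for some $r>0$ if $\alpha=1$. We may assume $s\le1/4$. Constants now depend on $u$, and bounded frequencies are handled by Bernstein's inequality.

\subsection{Time regularity of the profiles}
For $I=[t,t']$ of length $h$, write $\Delta_N=\|f_N(t')-f_N(t)\|_{L^2}$.
\begin{proposition}\label{time}
There is $\nu\in(0,1/4]$, with $\nu>s_*(\alpha)$ if $\alpha<5/4$, such that
\begin{equation}\label{hold}
\Delta_N\lesssim N^{-\nu}(N^\alpha h)^{1/2}\qquad\text{for }h\le N^{-\alpha}.
\end{equation}
\end{proposition}
\begin{proof}
We may take $I\subset[0,T]$. By duality, $\Delta_N\lesssim N\sup_\phi|\int_I\int u^2\phi|$, where $\phi$ runs over the unit free waves with spectrum in $N/2\le|\xi|\le2N$. Only products with a factor of frequency $\gtrsim N$ contribute. Lemma \ref{str} thus gives
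\begin{equation}\label{start}
\Delta_N\lesssim N^{5/4-\alpha-s}(N^\alpha h)^{3/4}\qquad\text{for }h\le N^{-\alpha}.
\end{equation}
This proves the proposition when $\alpha>5/4$, and when $\alpha=5/4$ and $s>0$.

To go further we use \eqref{dec}. For a high-high pair let $\mu=cNM^\alpha$ with $c$ small, and set
$$
G=\sum_{K\sim M\gtrsim N}\big(u_Ku_M-Q_{\le\mu}u_K\,Q_{\le\mu}u_M\big).
$$
The function $t\mapsto\int Q_{\le\mu}u_K\,Q_{\le\mu}u_M\,\phi\,dx$ is $O(N^{1/2})$, and by Lemma \ref{res} its spectrum avoids $[-\mu,\mu]$. Its integral over $I$ is therefore $O(N^{1/2}\min(h,\mu^{-1}))$, with an extra factor $M^{-2s}$ from the sizes of $u_K$ and $u_M$. For the low-high pairs we estimate $u_K\phi$ in $L^2_I$ by Lemma \ref{str}. Altogether, for $h\le N^{-\alpha}$,
\begin{equation}\label{three}
\Delta_N\lesssim N^{1-\alpha-s}(N^\alpha h)^{\frac12}\Big(1+\sum_{K\ll N}\|u_K\|_{\A(I)}\Big)+N^{\frac{5-\alpha}4}\|G\|_{L^{4/3}_IL^1}.
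\end{equation}
The case $(\alpha,s)=(5/4,0)$ is deduced from \eqref{three} in the appendix.

Let $\alpha<5/4$, so that $\delta=\sqrt{6s}-s-(\frac54-\alpha)>0$. Let $H(y)$ be the statement
$$
\Delta_N\lesssim N^{-s}(N^{\alpha+y}h)^{1/2}\qquad\text{for all }N\text{ and }h .
$$
For each $N$ it is trivial when $h\ge N^{-\alpha-y}$. By \eqref{start}, $H(1/3)$ holds. We claim that for $0<y\le1/3$, $H(y)$ implies $H(y')$ with $y'=\max(y-\delta,2y/3)$.

Let $h\le N^{-\alpha-y'}$. By $H(y)$, the Lipschitz bound $\Delta_K\lesssim K^{3/2}h$ and \eqref{bern}, we have $\|u_K\|_{\A(I)}\lesssim N^{(y-y')/2}\log N$ for $K\ll N$. Since $y-y'<y'$, the first term of \eqref{three} is acceptable. Next, $H(y)$ gives $\|Q_{>\mu}u_M\|_{L^\infty L^2}\lesssim M^{-s}(M^y/N)^{1/2}$, and likewise for $u_K$. Hence
$$
\|G\|_{L^\infty L^1}\lesssim\sum_{M\gtrsim N}M^{-2s}\min\big(1,(M^y/N)^{1/2}\big)\lesssim\big(N^{-2s/y}+N^{-2s-1/3}\big)\log N .
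$$
The last term of \eqref{three} is thus at most a constant times
$$
N^{-s}(N^{\alpha+y'}h)^{3/4}\;N^{\frac54-\alpha+s-\frac{3y'}4}\big(N^{-2s/y}+N^{-2s-1/3}\big)\log N .
$$
Both powers of $N$ produced by the last factors are negative. For the second this is because $\frac54-\alpha<\frac13$. For the first,
$$
\frac54-\alpha+s-\frac{2s}y=\sqrt{6s}-\delta-\frac{2s}y\le\frac{3y}4-\delta<\frac{3y'}4 .
$$
This proves the claim. So $H(y)$ holds for every $y>0$, and \eqref{hold} holds for every $\nu<s$.
\end{proof}

We now lower $s$. We take $s=0$ if $\alpha\ge5/4$, and $s_*(\alpha)<s<\nu$ otherwise. By \eqref{hold} and \eqref{bern}, $\|u_N\|_{\A(I)}\lesssim N^{-s}$ when $|I|\le N^{-\alpha}$. Summing Lemma \ref{str} over such intervals, and interpolating $L^4_TL^\infty$ with $L^\infty_TL^2$, we get
\begin{equation}\label{first}
\|u_N\|_{L^4_T}\lesssim N^{1/8-s},\qquad\|u_Ku_N\|_{L^2_T}\lesssim N^{-s}\quad(K\ll N).
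\end{equation}
For $h>N^{-\alpha}$, \eqref{hold} gives $\Delta_N\lesssim N^{-\nu}N^\alpha h$. Hence
\begin{equation}\label{Qhi}
\|Q_{>\lambda}u_N\|_{L^\infty L^2}\lesssim N^{-\nu}(N^\alpha/\lambda)^{1/2}\qquad(\lambda\gtrsim N^\alpha).
\end{equation}

\begin{lemma}\label{mod}
For $K\ge2$ and $\lambda\gtrsim1$,
$$
\|Q_{\le\lambda}\D u_K\|_{L^2(\R\times\K)}\lesssim K\Big(K^{-s}\log K+\sum_{M\gtrsim K,\ KM^\alpha\lesssim\lambda}\|u_M\|_{L^4_T}^2\Big).
$$
In particular, the sum is absent when $\lambda\le c_0K^{\alpha+1}$, for a small $c_0>0$.
\end{lemma}
\begin{proof}
We have $\D u_K=-1_{[0,T]}\px P_K(u^2)$, and we apply \eqref{dec}. The low-high pairs are bounded by \eqref{first}. The high-high pairs $(M',M)$ with $KM^\alpha\lesssim\lambda$ are bounded by H\"older's inequality.

For the remaining pairs let $\mu=cKM^\alpha\ge\lambda$. Split $u_M$ and $u_{M'}$ with $Q_{\le\mu}$, and split $1_{[0,T]}$ at time frequency $\mu$. By Lemma \ref{res}, $Q_{\le\lambda}P_K$ annihilates the product of the three low parts. The high part of $1_{[0,T]}$ has $L^2$ norm $O(\mu^{-1/2})$. By \eqref{Qhi} and Bernstein's inequality, the other terms have $L^2$ norm
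$$
\lesssim K^{1/2}(\mu^{-1/2}+M^{-\nu}K^{-1/2})\lesssim M^{-\nu}.
$$
The sum over $M\gtrsim K$ is $O(K^{-s})$.
\end{proof}

\subsection{The $L^4$ estimate}
Suppose that for some $0<y\le1/8$,
\begin{equation}\label{Y}
\|u_K\|_{L^4_T}\lesssim K^{y-s}\qquad\text{for all }K .
\end{equation}
By \eqref{first} this holds for $y=1/8$. Fix a large $N$, and apply Section \ref{ren} with $\lambda_K=c_0K\max(K,N)^\alpha$. Lemma \ref{mod} gives
$$
\|\D v_K\|_{L^2_T}\lesssim KN^{2y}\quad(K\lesssim N),\qquad\|\D v_K\|_{L^2_T}\lesssim K^{1-s}\log K\quad(K\ge N).
$$
Summing the same lemma over the dyadic modulations above $\lambda_K$, we also get
$$
\|u_K-v_K\|_{L^2_T}\lesssim\sum_{j\ge0}\frac K{2^j\lambda_K}\big(2^{j/\alpha}\max(K,N)\big)^{2y}\lesssim\max(K,N)^{2y-\alpha}.
$$
Finally $\|v_K\|_{L^4_T}\lesssim K^{y-s}$, by \eqref{Y}, \eqref{Qhi} and Bernstein's inequality.

By \eqref{g}, $g-u_N$ is $O(N^{-1/5-s})$ in $L^\infty_TL^2\cap L^4_T$. By \eqref{e}, $\|e\|_{L^2}\lesssim N^{1-\alpha+2y}\log N$. H\"older's inequality then bounds $Eg$ and the terms of \eqref{C} in $L^{4/3}_T$ by $N^{1-\alpha+3y}\log N$, with one exception.

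The exception consists of $\B(\D v_K,v_M)$ and $\B(v_K,\D v_M)$ for high-high pairs with $K,M>N$. We estimate them by $L^2_T\times L^4_T$, or alternatively by $L^2_T\times L^\infty_TL^2$ and Bernstein's inequality at the output frequency. Their total is then at most a constant times
\begin{equation}\label{exc}
\sum_{M>N}M^{-\beta}\log M\,\min(M^y,N^{1/4}),\qquad\beta=\alpha-1+2s .
\end{equation}
We have $\beta>1/50$. Indeed, otherwise $\alpha<5/4$, $s\le1/100$ and
$$
\sqrt{6s}-s+\alpha-1\le\sqrt{6s}-3s+\tfrac1{50}<\tfrac14,
$$
which contradicts $s>s_*(\alpha)$. Since $\frac14(1-\frac1{50y})\le\frac{50}{16}y<4y$, the sum \eqref{exc} is $O(N^{4y})$.

We have shown that $\|\P_0(Ug)\|_{L^{4/3}_T}\lesssim N^{4y}$, while $\|Ug\|_{L^\infty_TL^2}\lesssim N^{-s}$. By \eqref{L2}, \eqref{Y} holds with $y$ replaced by $(4y+s)/7$. By iteration it holds for every $y>s/3$.

If $s>0$, we conclude that $u\in X^r_T$ for every $0\le r<s/2$. If $s=0$, then $\alpha\ge5/4$ and $\beta\ge1/4$. Taking $y=1/100$ in the bounds above gives $\|\P_0(Ug)\|_{L^{4/3}_T}\lesssim N^{-1/5}$. Then \eqref{L1} gives $c_N(u)\lesssim\|u_N(0)\|_{L^2}+N^{-1/5}$, and $u\in X^0_T$. This proves Theorem \ref{main}(1). \qed

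\section{Nonuniqueness}\label{s5}
Let $\alpha<5/4$ and $s=s_*(\alpha)$. Replacing $u(t,x)$ by $-u(t,-x)$ changes the sign of $p$, so we may assume that $p'(\xi)>0$ for large $\xi$. Constants in this section depend only on $p$.

\subsection{Subsolutions}
Put $b=\sqrt{3/(8s)}$. Then $b>5$, $2s=\frac3{4b^2}$ and $\frac54-\alpha+s=\frac3{2b}$. Define
$$
N_q=\lceil\exp(b^q-2^q)\rceil,\qquad r_q=N_{q+1}^{-2s}e^{-q^2}.
$$
For a large integer $q$ we abbreviate
$$
N=N_q,\quad M=N_{q+1},\quad r=r_q,\quad r'=r_{q+1},\quad\varepsilon=e^{-q^2},\quad\ell=(MN)^{-1/2}.
$$
We write $\lessapprox$ for an inequality up to a factor $C(\log N)^C$. Such a factor is $e^{O(q)}$, so it is absorbed by any positive power of $\varepsilon$. We have $M\ge N^5$, $r'\le r^5$ and
\begin{equation}\label{par}
M^{\alpha-1}N(r\ell)^{1/2}\le\varepsilon r',\qquad\text{hence}\qquad\ell N^2r\le\varepsilon^2r'^2 .
\end{equation}
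Indeed, with $n_q=\log N_q$, the logarithm of $M^{\alpha-1}N(r\ell)^{1/2}/(\varepsilon r')$ equals
$$
\tfrac34\big(n_q-2b^{-1}n_{q+1}+b^{-2}n_{q+2}\big)+O(q^2)=-\tfrac34(1-2/b)^22^q+O(q^2).
$$

Let $\pi_\ell(x)=\frac1\pi\frac\ell{\ell^2+x^2}$ be the Poisson kernel, periodized on $\T$. Let $\gamma_r(x)=(r^{-2}+x^2)^{-1}$ on $\R$ and $\gamma_r=r^2$ on $\T$. Note that $\pi_\ell*\gamma_r\le2\gamma_r$. On $\T$, conditions of the form $|x|\le C/r$ are always considered to hold.

\begin{lemma}\label{ker}
If $|\px^jf|\le\ell^{-j}\pi_\ell$ for $j\le2$, then $|\Lambda f|\lessapprox\ell^{-\alpha}\pi_\ell$. If $n\ge1$ and $|\px^jf|\le n^j\gamma_r$ for $j\le2$, then $|\Lambda f|\lesssim n^\alpha\gamma_r$.
\end{lemma}
\begin{proof}
The kernel of $\Lambda P_K$ is $O(K^\alpha\pi_{1/K})$. For $K=1$ this holds because $p'''\in L^1(0,1)$, so that the second derivative of $\eta(\xi)p(\xi)/\xi$ is a finite measure. For $K\ge2$ the kernel of $\px^{-2}\Lambda P_K$ is $O(K^{\alpha-2}\pi_{1/K})$. Sum over $K$, using the first bound for $K\le\ell^{-1}$ (respectively $K\le n$) and the second otherwise, together with $\pi_{1/K}*\pi_\ell=\pi_{\ell+1/K}\le(1+\frac1{K\ell})\pi_\ell$.
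\end{proof}

Let $\kappa=(\log N)^2$. A \emph{subsolution of level $q$} is a pair $(u,R)$ on $[0,1]\times\K$, with $u\in C([0,1];H^1)$, $u(0)=0$ and
$$
u_t+Lu+\px(u^2+R)=0 ,
$$
which satisfies, for all $(t,x)$ and $0\le j\le3$,
\begin{equation}\label{sub}
\begin{gathered}
|\px^ju|\le N^{j+1},\qquad|\px^jR|\le N^jR,\qquad\|R(t)\|_{L^1}\le\kappa r,\\
R\ge\gamma_r/\kappa,\qquad R\le\kappa\gamma_r\ \text{ if $\K=\R$ and }|x|\ge10/r .
\end{gathered}
\end{equation}
These bounds imply $R\lessapprox Nr$.

\begin{proposition}\label{step}
For $q$ large, every subsolution $(u,R)$ of level $q$ gives rise to a subsolution $(u+W+Z,R')$ of level $q+1$ such that, for $0\le\theta\le1$,
$$
\|W(t)\|_{H^\theta}\lessapprox M^\theta r^{1/2},\qquad\|Z(t)\|_{H^\theta}\lessapprox M^\theta r'^{1/2},\qquad\|W\|_{L^2([0,1]\times\K)}\gtrapprox r .
$$
\end{proposition}
\begin{proof}[Proof of Theorem \ref{main}(2)]
Fix $q$ large. By Lemma \ref{ker}, the pair
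$$
u=-t\px\gamma_r,\qquad R=\gamma_r+t\Lambda\px\gamma_r-u^2
$$
is a subsolution of level $q$. We iterate Proposition \ref{step}. Since $M^sr^{1/2}=e^{-q^2/2}$, the increments are summable in $C([0,1];H^s)$. The stresses $R$ tend to $0$ in $L^\infty_tL^1_x$. The limit is therefore a solution with zero initial value. In $L^2([0,1]\times\K)$ the first $W$ has norm $\gtrapprox r$, while the sum of all the other terms has norm $\lessapprox r^{5/2}$. So the limit is not zero.
\end{proof}

\subsection{Construction of the perturbation}
At each time, $W$ will be a single wave packet of frequency $M$ and width $\ell$, moving at speed $v=p'(M)\sim M^\alpha$. It is accompanied by a positive bump $\rho$, which is part of the new stress and dominates the errors near the packet. Together they reproduce most of $R$ on time average.

Write $\gamma=\gamma_{r'}$ and $R^\flat=R-\gamma/(2\kappa)$. Then $R/2\le R^\flat\le R$ and $|\px^jR^\flat|\lesssim N^jR^\flat$. Cut $[0,1]$ into equal \emph{cycles} of length $\tau\sim C_1/(r'v)$, where $C_1$ is a large constant. We work in one cycle, starting at time $t_0$, and let $\bar R(x)$ be the time average of $R^\flat$ over it.

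Let $x_i=2\pi i/N$. Choose smooth bumps $\chi_i$ and $\tilde\chi_i$ at scale $1/N$, with values in $[0,1]$ and supported in $J_i=(x_i-10/N,x_i+10/N)$, such that $\sum\chi_i^2=1$ and $\tilde\chi_i=1$ on the support of $\chi_i$. We keep only the indices with $|x_i|\le3/r'$, and set
$$
m_i=\Big\lceil\frac{\bar R(x_i)}{\kappa rr'}\Big\rceil,\qquad e_0=\frac{c_1r'}\kappa,\qquad\bar\rho=\frac{e_0}{v\tau}\sum_im_i\tilde\chi_i .
$$
On $J_i$ we have $\bar R\sim\bar R(x_i)\gtrsim r'^2/\kappa$. Hence $\sum m_i\lesssim N/r'$. For $c_1$ small we also have $\bar\rho\le\bar R/2$ and $|\px^j\bar\rho|\lesssim N^j\bar R$.

Let $\zeta=\eta(r'x)$ on $\R$ and $\zeta=1$ on $\T$. Define
$$
a_i=\chi_i\zeta\Big(\frac{v\tau}{m_i}(\bar R-\bar\rho)\Big)^{1/2},\qquad\text{so that}\qquad|\px^ja_i|\lessapprox N^jr^{1/2}\quad(j\le3).
$$
A \emph{pass} through $J_i$ is a time interval of length $20/(Nv)$ during which a point $z(t)$ crosses $J_i$ at speed $v$. For $C_1$ large, the cycle has room for $m_i$ passes through each $J_i$, all disjoint in time. During such a pass we set $a(t)=a_i(z(t))$ and $e(t)=e_0\tilde\chi_i(z(t))$. At other times $a=e=0$.

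Take a real Schwartz function $\psi$ with spectrum in $[-1,1]$. Let $\psi_\ell$ be $\psi(\cdot/\ell)$, periodized on $\T$, and normalized in $L^2(\K)$. With $k=\psi_\ell^2$ and $\vartheta=Mx-p(M)t$, define
$$
W=\sqrt2\,a(t)\psi_\ell(x-z)\cos\vartheta,\qquad\rho=e(t)\pi_\ell(x-z).
$$
Then $W^2=a^2k(x-z)+H$, where $H=a^2k(x-z)\cos2\vartheta$. We remove $H$ by means of
$$
W_2=-\frac{2M}{p(2M)-2p(M)}\,H .
$$

Split $R^\flat=R_a+R_e+R_o$, where
$$
R_e=R^\flat\bar\rho/\bar R,\qquad R_a=\zeta^2(R^\flat-R_e),\qquad R_o=(1-\zeta^2)(R^\flat-R_e).
$$
All three parts are nonnegative. Define
$$
D_a=\int_{t_0}^t\big(a^2\delta_{z}-R_a\big)\,dt',\qquad D_e=\int_{t_0}^t\big(e\,\delta_{z}-R_e\big)\,dt',
$$
where $\delta_z$ is the Dirac mass at $z(t')$. A pass through $J_i$ contributes $a_i^2/v$ to $D_a$ and $e_0\tilde\chi_i/v$ to $D_e$. By the definitions of $a_i$ and $\bar\rho$, both $D_a$ and $D_e$ therefore vanish at the end of the cycle. We set
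$$
c=-\px(k*D_a+\pi_\ell*D_e),\qquad Z=W_2+c,\qquad u'=u+W+Z .
$$
Then $u'\in C([0,1];H^1)$ and $u'(0)=0$. Let
$$
S_1=\px^{-1}(\partial_t+L)W,\qquad S_2=\px^{-1}(\partial_t+L)W_2+H .
$$
A direct computation gives $u'_t+Lu'+\px(u'^2+R')=0$ with $R'=R^m+\mathcal E$, where
\begin{align*}
R^m&=\frac\gamma{2\kappa}+R_o+\rho,\\
\mathcal E&=(R_a-k*R_a)+(R_e-\pi_\ell*R_e)-S_1-S_2-\Lambda c-(u'^2-u^2-W^2).
\end{align*}

\subsection{Proof of Proposition \ref{step}}
Call $f$ \emph{negligible} if $|\px^jf|\lessapprox\varepsilon M^j(\rho+\gamma)$ for $j\le3$. We show that $\mathcal E$ is negligible. In steps 1 and 2 each derivative falls on a phase or on a profile of width $\ell$, and so costs at most $M$. We use repeatedly that $e=e_0\gtrapprox r'$ on the support of $a$, and that a function bounded by $1$ and supported in $|x|\le4/r'$ is $O(r'^{-2}\gamma)$.

\emph{1. The linear errors.} We have
$$
(\partial_t+L)\big[a\psi_\ell(x-z)e^{i\vartheta}\big]=e^{i\vartheta}\big[\dot a+ia\big(p(M+D)-p(M)-vD\big)\big]\psi_\ell(x-z).
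$$
Here $|\dot a|\lessapprox vNr^{1/2}$, and the multiplier has size $M^{\alpha-1}\ell^{-2}\sim vN$ on the spectrum of $\psi_\ell$. The operator $\px^{-1}$ gains $M^{-1}$, and Schwartz decay at scale $\ell$ is preserved. Hence
$$
|S_1|+N|W|\lessapprox M^{\alpha-1}N(r\ell)^{1/2}\pi_\ell(x-z),
$$
and $S_1$ and $NW$ are negligible by \eqref{par}. In $S_2$ the leading terms cancel, by the choice of $W_2$. What remains is $\lessapprox r(M\ell)^{-1}\pi_\ell(x-z)=\ell Nr\,\pi_\ell(x-z)$, which is negligible.

\emph{2. The correctors.} The pass in progress contributes $v^{-1}a_i^21_{x<z}$ to $D_a$ and $v^{-1}e_0\tilde\chi_i1_{x<z}$ to $D_e$. The rest of $D_a$ and $D_e$ has $j$-th derivative $\lessapprox N^{j+1}r\tau$ for $j\le3$. All these functions are supported in $|x|\le4/r'$.

Accordingly we write $c=c^{(0)}+c^{(1)}+c^{(2)}$. The term $c^{(0)}=v^{-1}(a^2k+e\pi_\ell)(x-z)$ comes from the jumps at $z$. The term $c^{(1)}$ comes from the derivatives of $a_i^2$ and $e_0\tilde\chi_i$ in the current pass, and $c^{(2)}$ from the rest. We use Lemma \ref{ker}, together with $N\le\ell^{-\alpha}$, $\ell^{-\alpha}/v\lesssim\ell N$ and $N^\alpha/v\lesssim(\ell N)^2$. This gives
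\begin{align*}
N|W_2|+N|c^{(0)}|+|\Lambda c^{(0)}|&\lessapprox\ell N\,\frac r{r'}\,\rho,\\
N|c^{(1)}|+|\Lambda c^{(1)}|&\lessapprox\frac{\ell N^2r}{r'^2}\,\gamma,\\
N|c^{(2)}|+|\Lambda c^{(2)}|&\lessapprox\frac{N^{\alpha+2}r\tau}{r'^2}\,\gamma\lesssim\frac{(\ell N^2r)^2}{rr'^3}\,\gamma .
\end{align*}
For $c^{(1)}$ we let $\Lambda$ act on $k$ and $\pi_\ell$, and for $c^{(2)}$ on the smooth parts of $D_a$ and $D_e$. By \eqref{par}, $\Lambda c$ and $NZ$ are negligible. Also $|\px^jZ|\le M^j$, since $|W_2|+|c^{(0)}|\lessapprox r/(v\ell)\lesssim\ell Nr$.

\emph{3. The quadratic errors.} We have $u'^2-u^2-W^2=2(u+Z)W+(2u+Z)Z$. This is negligible because $NW$ and $NZ$ are, and $|\px^ju|+|\px^jZ|\lesssim NM^j$.

\emph{4. The mollification errors.} The functions $R_a$ and $R_e$ are supported in $|x|\le4/r'$ and have $j$-th derivative $\lessapprox N^{j+1}r$. Moreover $\int k=1$ and $k\lesssim\pi_\ell$. Hence both errors are
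$$
\lessapprox Nr\int\pi_\ell(y)\min(1,N|y|)\,dy\lessapprox\ell N^2r ,
$$
and for $|x|\ge8/r'$ they are $\lessapprox\ell r\,x^{-2}$. For $1\le j\le3$ their $j$-th derivatives are $\lessapprox N^{j+1}r\,r'^{-2}\gamma\le M^j\ell N^2r\,r'^{-2}\gamma$. They are negligible by \eqref{par}.

\emph{5. Conclusion.} We have shown that $|\px^j\mathcal E|=o(M^j)R^m$ as $q\to\infty$, for $0\le j\le3$. The term $R_o$ vanishes on $\T$. On $\R$ it is supported in $|x|\ge1/r'$, where $R\le\kappa\gamma_r\le2\kappa\gamma$. Hence $|\px^jR^m|=o(M^j)R^m$ for $1\le j\le3$. It follows that
$$
\tfrac12R^m\le R'\le2R^m,\qquad|\px^jR'|\le M^jR' .
$$
In particular $R'\ge\gamma/(4\kappa)$ and $\|R'(t)\|_{L^1}\le5\kappa r'$, and on $\R$ we have $R'\le5\kappa\gamma$ for $|x|\ge10/r'$. Since $(\log M)^2\ge25\kappa$, these are the bounds on $R'$ in \eqref{sub} at level $q+1$. The bound on $u'$ follows from $|\px^jW|\lessapprox M^j(r/\ell)^{1/2}$.

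The $H^\theta$ bound on $W$ is immediate. The one on $Z$ follows from $\|\px^jZ\|_{L^\infty}\le M^j$ and $\|\px^jZ\|_{L^1}\lessapprox M^jr'$. Finally,
$$
\iint W^2=\int_0^1a^2\,dt=\iint R_a\gtrsim r^2/\kappa .\qed
$$

\section{Appendix: the case $\alpha=5/4$ and $s=0$}
We prove \eqref{hold} for $p(\xi)=\xi|\xi|^{5/4}$ and $s=0$. The difficulty is to sum over $M$ in the term $G$ of \eqref{three}. We shall show that the forcing $u^2$ cannot act efficiently on many frequencies at once.

We use the following case of \cite[Theorem 1.3]{Wu}. Let
$$
\mathsf Ef(\tau,y)=\int_{1/4}^4e^{i(y\xi-\tau\xi^{9/4})}f(\xi)\,d\xi .
$$
Partition $[1/4,4]$ into intervals $\sigma$ of length $1/K$, and let $\mathrm{Br}_Af$ be the $A$-th largest of the numbers $|\mathsf E(1_\sigma f)|$. Let $X$ be a union of unit discs in a disc of radius $R$, with $O(\varrho)$ of them in any disc of radius $\varrho\ge1$. If $K\le R^{\varepsilon^4}$ and $A\ge R^{\varepsilon'}$, where $0<\varepsilon'<\log K/\log R$, then
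\begin{equation}\label{wu}
\|\mathrm{Br}_Af\|_{L^2(X)}\le C_{\varepsilon,\varepsilon'}R^\varepsilon|X|^{2/9}\|f\|_{L^2}.
\end{equation}

Let $M$ be large. Let $\J_M$ be the set of dyadic time intervals of length $\delta_M$, the largest power of $2$ below $cM^{-\alpha}$, with $c$ small. An \emph{$M$-wave} is a free wave of norm at most $1$ with spectrum in $M/2\le|\xi|\le2M$. For $J\in\J_M$ put
$$
[F]_{q,J}=M^{-1/4}|J|^{-1/q}\|F\|_{L^q_JL^\infty}.
$$
By Lemma \ref{str}, $[\phi]_{4,J}\lesssim1$ for every $M$-wave $\phi$. An \emph{$M$-tube} of width $w$ is a set $\{|x-x_0-v_0t|\le w\}$ with $|v_0|\lesssim M^\alpha$.

\begin{lemma}\label{conc}
There is $\epsilon>0$ such that, for every $M$-wave $\phi$ and every $J\in\J_M$, there is a union $E$ of $n$ $M$-tubes of width $w\in[M^{-1},1]$ with
$$
nw^{1/2}\lesssim M^{-\epsilon},\qquad[1_{E^c}\phi]_{2,J}\lesssim M^{-\epsilon}.
$$
\end{lemma}
\begin{proof}
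We may assume that $J$ starts at $0$ and that the frequencies are positive. Let $\varepsilon=10^{-4}$, $K=M^{\varepsilon^4}$, $A=\lceil K^{1/100}\rceil$ and $\beta=K^{-1/10}$. Splitting $\phi$ into three parts, we may assume that $\phi=\sum\phi_\sigma$, where $\sigma$ runs over a partition into intervals of length $M/K$ and $\phi_\sigma$ has spectrum in the middle third of $\sigma$.

Let $P_\sigma$ be a smooth cutoff supported in $\sigma$ and equal to $1$ on its middle third. Partition $\K$ into intervals $Y$ of length $\sim K^{-1/2}$, and set
$$
\phi_{\sigma,Y}=e^{-tL}P_\sigma(1_Y\phi_\sigma(0)).
$$
On $\T$ these packets are periodizations of packets on $\R$, with which we work. Their squared norms sum to at most $1$, and every subsum has norm at most $1$. For $|t|\le2\delta_M$, integration by parts shows that each packet is $O(M^{-10})$, with rapid decay, outside an $M$-tube of width $w\sim K^{-1/2}$.

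Let $E$ be the union of the tubes of the packets with norm greater than $\beta$. Then $nw^{1/2}\lesssim K^{1/5-1/4}$. It remains to bound the sum of the other packets. In the variables $(\tau,y)=(M^{\alpha+1}t,Mx)$ this sum equals $M^{1/2}\mathsf Ef$ with $\|f\|_{L^2}\lesssim1$. We must show that
$$
\|\mathsf Ef\|_{L^2_\tau L^\infty_y}\lesssim M^{1/4-\epsilon}\qquad\text{on }0\le\tau\le M^{\alpha+1}\delta_M .
$$
Since $\mathsf Ef$ is its own convolution with a fixed Schwartz function, it suffices to bound $\|\mathsf Ef\|_{L^2(X)}$ uniformly over the unions $X$ of unit discs in $|\tau|\le2M^{\alpha+1}\delta_M$ having $O(1)$ discs per unit of time. Pointwise,
$$
|\mathsf Ef|\lesssim A\max_\sigma|\mathsf E(1_\sigma f)|+K\,\mathrm{Br}_Af .
$$
For each $\sigma$ the tubes have bounded overlap. Up to a negligible error, the maximum is therefore bounded by the $\ell^4$ sum of the packets. By the $L^4L^\infty$ estimate, the first term contributes $O(AM^{1/4}\beta^{1/2})=O(M^{1/4}K^{-1/25})$.

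For the second term, cut $X$ into squares of side $M$. On each square, apply \eqref{wu} with $R\sim M$ to the packets whose tubes meet it. Each tube meets $O(1)$ squares, so the total is $O(KM^{2/9+\varepsilon})$. Since $2/9<1/4$, the lemma follows.
\end{proof}

\begin{lemma}\label{tube}
Let $M'\ll M$, and let $S$ be an $M'$-tube of width $w\in[M^{-1},1]$. Then $[1_S\phi]_{2,J}^2\lesssim w^{1/2}$ for every $M$-wave $\phi$ and every $J\in\J_M$.
\end{lemma}
\begin{proof}
Apply the $TT^*$ argument along an arbitrary measurable curve $x(t)$ in $S$. For $|t-t'|\ge CwM^{-\alpha}$ the difference $|x(t)-x(t')|$ is much smaller than $M^\alpha|t-t'|$. The kernel bounds in the proof of Lemma \ref{str} then give $O(M^{-1}+M(M^{\alpha+1}|t-t'|)^{-2})$. For smaller $|t-t'|$ they give $O((M^{\alpha-1}|t-t'|)^{-1/2})$. Schur's test yields $\|1_S\phi\|^2_{L^2_JL^\infty}\lesssim w^{1/2}M^{1/2-\alpha}$.
\end{proof}

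For $t\in J\in\J_M$ define
$$
r_M(t)=\sup_\phi M^{-1/4}|J|^{-1}\int_{J\cap[0,T]}\int u^2|\phi|\,dx\,dt' ,
$$
where the supremum is over $M$-waves. Then $r_M\lesssim1$. Since $\alpha=5/4$, the oscillation of $f_M$ on $J$ is $O(r_M)$.

\begin{lemma}\label{carl}
For $N$ large and $I\in\J_N$, we have $\sum_{M\ge N}\int_Ir_M^{3/2}\,dt\lesssim|I|$.
\end{lemma}
\begin{proof}
It suffices to bound the sum $\Sigma$ over a finite set of $M\ge N$ whose mutual ratios are at least $C_0$. On each $J\in\J_M$ choose a wave $\phi$ attaining half the supremum, and put $F_M=r_M^{1/2}M^{-1/4}|\phi|$. Let $E_M$ be the set that coincides over each $J$ with the set given by Lemma \ref{conc}. Since $u^2\in L^\infty_TL^1$,
$$
\Sigma\lesssim|I|^{2/3}\Big\|\sum_MF_M\Big\|_{L^3_IL^\infty}.
$$
For nonnegative numbers $x_M$, telescoping gives
$$
\sum x_M=\max x_M+\sum_{M'}\min\big(x_{M'},\max_{M>M'}x_M\big).
$$
We apply this to $x_M=1_{E_M}F_M$ and obtain
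$$
\sum_MF_M\le\sum_M1_{E_M^c}F_M+\max_MF_M+\sum_{M'}1_{E_{M'}}\max_{M>M'}F_M .
$$
Bound each maximum by the $\ell^3$ sum, and use $[F]_{3,J}\le[F]_{2,J}^{1/3}[F]_{4,J}^{2/3}$. By Lemmas \ref{conc} and \ref{tube}, the three terms have $L^3_IL^\infty$ norms at most a constant times
$$
\sum_MM^{-\epsilon/3}\Sigma^{1/3},\qquad\Sigma^{1/3},\qquad\sum_{M'}M'^{-\epsilon/6}\Sigma^{1/3}
$$
respectively. Hence $\Sigma\lesssim|I|^{2/3}\Sigma^{1/3}$.
\end{proof}

The functions $\tilde r_M=\sum_{j\in\Z}\langle j\rangle^{-3}r_M(\cdot+j\delta_M)$ are constant on the intervals of $\J_M$, and they also satisfy the bound of Lemma \ref{carl}. Expanding the square and using that bound twice, we get
\begin{equation}\label{JN}
\Big\|\sum_{M\gtrsim N}\tilde r_M^{3/2}\Big\|_{L^2(I)}\lesssim N^{-\alpha/2}\qquad\text{for }|I|\le N^{-\alpha}.
\end{equation}
Let $\mu\sim NM^\alpha$, as in the definition of $G$. Then $\|Q_{>\mu}u_M(t)\|_{L^2}\lesssim\tilde r_M(t)$, and by \eqref{start} this norm is also $O(N^{-3/4})$. Since $\sum_M\|u_M(t)\|_{L^2}^2\lesssim1$, the Cauchy--Schwarz inequality gives
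$$
\|G(t)\|_{L^1}\lesssim d+d^2,\qquad d^2=N^{-3/8}\sum_{M\gtrsim N}\tilde r_M^{3/2}.
$$
By \eqref{JN} and H\"older's inequality, the last term of \eqref{three} is $O(N^{-3/16}(N^\alpha h)^{1/4})$.

By \eqref{start} and \eqref{bern}, $\|u_K\|_{\A(I)}\lesssim1$ for $K\ll N$. So the first term of \eqref{three} is $O(N^{-1/4}\log N\,(N^\alpha h)^{1/2})$, and
$$
\Delta_N\lesssim N^{-3/16}(N^\alpha h)^{1/4}.
$$
The geometric mean of this bound and \eqref{start} is \eqref{hold} with $\nu=3/32$. \qed

\end{document}
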